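# The critical window for percolation on random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernardi, Curien and Miermont conjectured that the largest cluster of critical site or bond percolation on a uniform triangulation with $n$ faces has about $n^{7/8}$ vertices. We prove this, with no logarithmic corrections, for $d$-angulations with any $d\ge3$. We show that the critical window has width $n^{-1/4}$. Above the window there is a unique giant cluster, whose density we compute exactly. Below it we determine the susceptibility and the exponent of the largest cluster.

## 1. Introduction

Fix $d\ge3$. Put $\nu=1$ if $d$ is even and $\nu=2$ if $d$ is odd. For $n$ a multiple of $\nu$, let $\mathsf M_n$ be a uniform rooted planar map with $n$ faces, all of degree $d$. Loops and multiple edges are allowed. The map has $V_n=2+(d-2)n/2$ vertices.

Perform Bernoulli site or bond percolation with parameter $p$, and let $L_1\ge L_2\ge\cdots$ be the numbers of vertices of the open clusters. Probabilities refer to both the map and the percolation.

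### Previous results

Percolation thresholds on infinite triangulations and quadrangulations were found in [An, AC, MN, Ri, BCM]. Bernardi, Curien and Miermont [BCM] showed that clusters in Boltzmann triangulations are themselves Boltzmann maps. They conjectured that $L_1\approx n^{7/8}$ for critical site and bond percolation when $d=3$. Curien and Richier [CR] determined the tail of the root cluster for bond percolation on bipartite Boltzmann maps of unconditioned size.

More is known for site percolation on triangulations. Ménard [Me] computed the percolation probability on the infinite triangulation and the critical volume tail $n^{-1/7}$. Albenque and Ménard [AM] proved that at $p=1/2$ the root cluster of $\mathsf M_n$ has mean size of order $n^{3/4}$. This implies the conjectured upper bound in that model.

To my knowledge, the lower bound was open in every model, as was the upper bound for bond percolation, and there were no results for $p$ depending on $n$.

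### New results

A *disc* of perimeter $\ell$ is a rooted map whose root face has degree $\ell$ and whose other faces, called inner, have degree $d$. Its boundary need not be simple. Let $N(\ell,m)$ count discs with $m$ inner faces, with $N(0,0)=1$, and set
$$G_t(x)=\sum_{\ell,m}N(\ell,m)\,t^mx^{-\ell-1}.$$
Let $t_c$ be the radius of convergence in $t$. For $t\le t_c$, the function $G_t$ is analytic off an interval $[a(t),b(t)]$, written $[a_c,b_c]$ at $t_c$. Define
$$\Phi_t(x)=x+f(G_t(x)),\qquad (f(w),u_0)=\begin{cases}\big((1/p-1)w,\ 1\big)&\text{(bond)},\\ \big(-(1-p)/w,\ p\big)&\text{(site)}.\end{cases}$$
The function $\kappa(p)=\Phi_{t_c}'(b_c+)$ is increasing and has a simple zero $p_c\in(0,1)$. For $p\ge p_c$ put
$$\Lambda(p)=\frac{\Phi_{t_c}(b_c)-\max_{x\le a_c}\Phi_{t_c}(x)}{b_c-a_c},\qquad \theta(p)=u_0\sqrt{\frac{\kappa(p)}{\Lambda(p)}}.$$

**Theorem.** *Consider site or bond percolation on $\mathsf M_n$ with $p=p_n$. Put $\varepsilon=p-p_c$ and $\lambda=\varepsilon n^{1/4}$.*

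**(a)** *If $\lambda$ is bounded, then $L_1/n^{7/8}$ is tight in $(0,\infty)$:*
$$\lim_{A\to\infty}\liminf_{n\to\infty}\mathbb P\big(A^{-1}n^{7/8}\le L_1\le An^{7/8}\big)=1.$$
*Moreover, all moments of $L_1/n^{7/8}$ are bounded.*

**(b)** *If $\lambda\to+\infty$ and $\limsup p_n<1$, then in probability*
$$\frac{L_1}{\theta(p)V_n}\to1,\qquad \frac{L_2}{L_1}\to0.$$
*As $\varepsilon\downarrow0$, we have $\theta(p)\sim K_1\varepsilon^{1/2}$.*

**(c)** *If $\lambda\to-\infty$ and $\varepsilon\to0$, then $\mathbb E\sum_iL_i^2\sim K_2\,n|\varepsilon|^{-3}$. For every $\eta>0$,*
$$\mathbb P\big(|\lambda|^{-\eta}\le|\varepsilon|^{7/2}L_1\le|\lambda|^{\eta}\big)\to1.$$
*In particular, $L_1/n^{7/8}\to0$ in probability.*

*The constants $K_1,K_2>0$ depend only on $d$ and the type of percolation.*

Part (a) with $d=3$ and $p=p_c$ proves the conjecture. We do not prove that $L_1/n^{7/8}$ converges in law.

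**Examples.** For $d=3$ one has $G_{t_c}(b_c)^2=\sqrt3/12$ and $G_{t_c}'(b_c)=-\sqrt3/6$. This gives the known thresholds $1/2$ (site) and $(2\sqrt3-1)/11$ (bond). For $d=4$ one has $b_c^2=8$, $G_{t_c}(b_c)=b_c/6$ and $G_{t_c}'(b_c)=-1/2$. Hence
$$\theta_{\rm bond}(p)=\sqrt{\frac{3(3p-1)}{5p+1}},\qquad \theta_{\rm site}(p)=p\sqrt{\frac{9p-5}{3p+1}}.$$

### Method

The key idea is that of [Me]. By the gasket decomposition [BBG, BCM], a cluster is a Boltzmann map whose face weights depend on the size variable $t$. One applies the universal formulas for Boltzmann maps to it and studies the singularity in $t$. We add two ingredients:

1. The change of variable $\Phi_t$ gives the disc function of the cluster, so its face weights never have to be computed.
2. At most one cluster separates three given faces. Its existence is therefore a first-moment question, which the pair-of-pants formula answers.

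Positive constants $c,C$ may change from line to line. We write $(x)_k=x(x-1)\cdots(x-k+1)$.

## 2. Universal formulas for Boltzmann maps

Give weight $u$ to each vertex and $q_k$ to each face of degree $k$. Let $F(u,q)$ be the total weight of rooted planar maps with at least one edge, each divided by twice its number of edges. Let $W_\ell$ be the weight of rooted maps with an unweighted root face of degree $\ell$, with $W_0=u$. Put
$$W(z)=\sum_\ell W_\ell z^{-\ell-1},\qquad Q(z)=\sum_kq_kz^{k-1}.$$

Write $\langle\cdot\rangle$ for the average over $\psi\in[0,\pi]$. Define series $S$ and $\gamma$, with $(S,\gamma)=(0,\sqrt u)$ at $q=0$, by
$$X=S+2\gamma\cos\psi,\qquad S=\langle Q(X)\rangle,\qquad\gamma^2=u+\gamma\langle Q(X)\cos\psi\rangle.\tag{1}$$
Put $c_\pm=S\pm2\gamma$ and $M(z)=1-\big\langle\frac{Q(z)-Q(X)}{z-X}\big\rangle$. We use the classical disc, sphere and cylinder formulas [Ey, Ch. 3; BDG; Bu]:
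$$W=\tfrac12\Big(z-Q(z)-M(z)\sqrt{(z-c_+)(z-c_-)}\Big),\qquad\partial_uW=\frac1{\sqrt{(z-c_+)(z-c_-)}},\tag{2}$$
$$\partial_u^2F=\log\frac{\gamma^2}u,\qquad\partial_{q_j}W=\frac{\partial_uW}{j}\sum_{r\ge1}r\zeta^r\langle X^j\cos r\psi\rangle.\tag{3}$$
Here $z=S+\gamma(\zeta+\zeta^{-1})$ with $|\zeta|<1$. These identities hold as formal series, and as convergent ones when $|q_k|\le\eta^k$ with $\eta$ small.

For a variation $\delta$ of $q$, set
$$\mu_\pm=M(c_\pm)=1-\langle Q'(X)(1\pm\cos\psi)\rangle,\qquad h_\pm(\delta)=\langle(\delta Q)(X)(1\pm\cos\psi)\rangle.$$
Differentiating (1) gives
$$\partial_uc_\pm=\pm\frac1{\gamma\mu_\pm},\qquad\delta c_\pm=\frac{h_\pm(\delta)}{\mu_\pm}.\tag{4}$$

Define the *edge coefficients* $A_j^\pm$ by
$$\pm W(c_\pm\pm Z)=(\text{analytic in }Z)-\sum_{j\ge0}A_j^\pm Z^{j+1/2}.$$
Thus $A_0^\pm=\gamma^{1/2}\mu_\pm$. Comparing half-integer powers in the second identity of (2) gives
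$$\partial_uc_\pm=\pm\frac{\gamma^{-1/2}}{A_0^\pm},\qquad\partial_uA_j^\pm=\Big(j+\frac32\Big)\frac{\gamma^{-1/2}A_{j+1}^\pm}{A_0^\pm}-\binom{-1/2}{j+1}(4\gamma)^{-j-3/2}.\tag{5}$$

The third derivative of $F$ in $q$ is given by the pair-of-pants formula [Ey, Ch. 3]:
$$F'''(\delta_1,\delta_2,\delta_3)=\sum_\pm\pm\frac{\gamma}{2\mu_\pm}\prod_{i=1}^3h_\pm(\delta_i)=\frac12\sum_\pm\pm(A_0^\pm)^2\prod_{i=1}^3\delta_ic_\pm.\tag{6}$$
To obtain it in this form, note that by (3), $F_{ij}=\partial_{q_i}\partial_{q_j}F$ is a fixed polynomial in $c_\pm$. By (2) and (4),
$$\partial_uF_{ij}=\tfrac1i\partial_{q_j}\langle X^i\rangle=\tfrac12\sum_\pm h_\pm(\partial_{q_i})h_\pm(\partial_{q_j})/\mu_\pm.$$
The two numbers $\mu_\pm$ can be varied independently with $c_\pm$ fixed. So (4) gives $\partial F_{ij}/\partial c_\pm=\pm\frac\gamma2h_\pm(\partial_{q_i})h_\pm(\partial_{q_j})$, and (6) follows.

Finally, replacing $W(z)$ by $\sigma W(\sigma z)$ divides $c_\pm$ and $\gamma$ by $\sigma$, and multiplies $A_j^\pm$ by $\sigma^{j+3/2}$. This rescaling preserves (5) and the last expression in (6). It changes $\log(\gamma^2/u)$ only by a constant.

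## 3. Discs

In this section $u=1$ and $q_k=t\mathbf 1_{k=d}$. Thus $W=G_t$ and $(c_-,c_+)=(a,b)$. Throughout the paper,
$$s=\sqrt{1-t/t_c}.$$

Equations (1) form a positive irreducible polynomial system for $R=\gamma^2$ and $S$. For even $d$ we have $S=0$, and $S$ is omitted. The Drmota–Lalley–Woods theorem [Dr; FS, Thm VII.6] gives the following facts:

- $R$ and $S$ continue to a $\Delta$-domain, and their dominant singularities are the points $t^\nu=t_c^\nu$.
- Near $t_c$ they are analytic in $s$, with strictly negative derivatives at $s=0$.

In particular, $b=b_c-\beta s+O(s^2)$ with $\beta>0$.

By (4), $\mu_+>0$ for $t<t_c$, and $\mu_+\asymp s$ as $t\uparrow t_c$. The difference $\mu_--\mu_+=2\langle Q'(X)\cos\psi\rangle$ vanishes for even $d$. It is positive for odd $d$, including at $t_c$.

Integrating the second identity of (2) over $u\in[0,1]$ shows that $G_t$ is the Stieltjes transform of a mixture of arcsine laws supported in $[a,b]$.

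Let $\pi_j$ be the law after $j$ steps of the walk that moves by $\pm1$ with probability $\gamma/b$ each, and otherwise stays put. Then (3) reads
$$(\partial_{q_j}G_t)(b+v^2)=\frac{b^j}{j\,v\sqrt{b-a+v^2}}\sum_{r\ge1}r\zeta^r\pi_j(r),\tag{7}$$
where $\zeta=1-O(v)$ is analytic in $(s,v)$ near the origin. By (3), $\partial_tG_t(x)$ stays bounded as $t\uparrow t_c$ when $x$ is off the cut. Therefore
$$\partial_sG_t(x)\big|_{s=0}=0\qquad\text{for }x\notin[a_c,b_c].\tag{8}$$

**Lemma 1.** *The function $g(s,v)=G_t(b+v^2)$ is analytic near $(0,0)$, and*
$$g=g_0-g_2v^2+\alpha v^3+\beta g_2s-\tfrac32\alpha\beta sv+O(|v|^4+|sv^2|+|s|^2),\tag{9}$$
*with $g_0,g_2,\alpha>0$. Moreover,*
$$\sum_mN(\ell,m)t_c^m\le Cb_c^\ell\,\ell^{-5/2}.\tag{10}$$

*Proof.* Analyticity follows from (2). By (8),
$$\partial_sg(0,v)=-\beta\,\partial_vg(0,v)/(2v).$$
This forces $\partial_vg(0,0)=0$ and gives the form (9). The coefficient of $v$ in $g$ is $-\gamma^{1/2}\mu_+$ and $\mu_+\asymp s$, so $\alpha>0$. The Stieltjes representation gives $g_0,g_2>0$.

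Hence $G_{t_c}$ has a singularity of exponent $3/2$ at $b_c$. For odd $d$ we have $|a_c|<b_c$, and for even $d$ the function $G_{t_c}$ is odd. Singularity analysis gives (10). ∎

It follows that $\kappa=1-f'(g_0)g_2$. Cauchy–Schwarz gives $g_2>g_0^2$, so in both models $\kappa$ has a simple zero $p_c\in(0,1)$.

**Lemma 2.** *There are constants $C_\ell$ such that $N(\ell,m)\sim C_\ell t_c^{-m}m^{-5/2}$ as $m\to\infty$, uniformly for $1\le\ell=o(\sqrt m)$ with $\ell+dm$ even.*

*Proof.* Euler's formula and (2) give
$$\big(1+\ell/2+(d-2)m/2\big)N(\ell,m)=[t^m]\langle X^\ell\rangle.$$
Here $\langle X^\ell\rangle$ is a positive combination of monomials $R^iS^j$ with $2i+j=\ell$.

Divide such a monomial by its value at $t_c$. The quotient has modulus at most $1$ in a fixed, sufficiently thin $\Delta$-domain, because $|R|\le R(t_c)$ and $|S|\le S(t_c)$ there. Near $t_c$ it equals
$$\exp\big(-ys+O(\ell|s|^2)\big)=1-ys+O(\ell^2|s|^2),\qquad y\asymp\ell.$$
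The transfer theorem [FS, Ch. VI] gives its coefficients with relative error $O(\ell/\sqrt m)$. ∎

Opening the root edge identifies $\mathsf M_n$ with a uniform disc of perimeter $2$. We set
$$\omega_n=\frac{N(2,n)}{dn}\sim C\,t_c^{-n}n^{-7/2}.$$

## 4. Exact formulas for clusters

### The gasket decomposition

Cut a percolated map along a cluster $\mathcal C$ having at least one edge. Each face of $\mathcal C$ of degree $k$ becomes an *island*. This is a disc with simple boundary of length $k$ and at least one inner face, satisfying the following condition.

- **Bond:** every inner edge touching the boundary is closed.
- **Site:** every inner edge touching the boundary leads to a closed inner vertex.

Conversely, filling the faces of any open map with islands makes that map a cluster.

Let $I_k(t)$ be the total weight of islands, with weight $t$ per inner face and the percolation weights of inner edges or vertices. From now on,
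$$q_k(t)=p^{k/2}I_k(t)\ \ \text{(bond)},\qquad q_k(t)=I_k(t)\ \ \text{(site)},$$
and $F,W,Q,S,\gamma,c_\pm,\mu_\pm,A_j^\pm$ refer to these weights. They are evaluated at $u=u_0$ unless stated otherwise. Rooting on an edge of the cluster, the decomposition gives
$$F(u,q(t))=\sum_n\omega_nt^n\,\mathbb E\sum_{\mathcal C}(u/u_0)^{|\mathcal C|},\tag{11}$$
where $|\mathcal C|$ is the number of vertices. An island of perimeter $k$ has at least $k/d$ faces. Hence $q_k\le(Ct)^{k/d}$ for small $t$, and Section 2 applies.

In the bond case we rescale $W$ with $\sigma=\sqrt p$, as at the end of Section 2.

**Lemma 3.** *For small $t$ and large $x$, we have $W(\Phi_t(x))=G_t(x)$.*

*Proof.* Fill all faces except the root face with islands. This shows that, before rescaling, $W_\ell$ counts discs weighted by the probability that their whole boundary is open. In the bond case there is an extra factor $p^{-\ell/2}$.

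So in the site case, $W$ counts discs with weight $p$ per boundary vertex. In the bond case, after rescaling, it counts discs with weight $1/p$ per edge having both sides on the root face.

Let $K(w)=\sum_{k\ge1}K_kw^k$ count discs with simple boundary, including the single edge with weight $w^2$. A disc other than the vertex map consists of the simple component containing its root edge, with an arbitrary disc attached at each outer corner of that component. Therefore $xG_t=1+K(G_t)$, and
$$zW=p+K(W)\ \ \text{(site)},\qquad zW=1+K(W)+(1/p-1)W^2\ \ \text{(bond)}.$$
Setting $W=G_t(x)$ gives $z=\Phi_t(x)$. ∎

This boundary decomposition is classical, and was used for site percolation in [CK]. The $K_k$ are free cumulants [BG]. In that language, Lemma 3 describes a free compression [NS] or a free convolution with a semicircle law [Bi].

**Lemma 4.** *For $0<t<t_c$, the function $\Phi_t$ has exactly one critical point $x_+>b$ and one critical point $x_-<a$, both nondegenerate. The functions $c_\pm$ and $A_j^\pm$ continue analytically along $(0,t_c)$. They are given by $c_\pm=\Phi_t(x_\pm)$ and by the expansion of $G_t\circ\Phi_t^{-1}$ at $c_\pm$. Moreover, $A_0^\pm>0$ and $c_+-c_-\ge p(b-a)$.*

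*Proof.* In both models,
$$\Phi_t(x)=p'x+\text{const}+\int\frac{\tau(dy)}{x-y},$$
where $p'\in\{p,1\}$ and $\tau$ is a nonzero positive measure on $[a,b]$. For sites, this is the Nevanlinna representation of $1/G_t$.

Thus $\Phi_t''>0$ on $(b,\infty)$ and $\Phi_t''<0$ on $(-\infty,a)$. The derivative $\Phi_t'$ tends to $p'$ at infinity. It tends to $-\infty$ at $a$ and $b$, because $G_t$ has square-root singularities there. This gives the critical points, their analyticity in $t$, and the bound $\Phi_t(x_+)-\Phi_t(x_-)\ge p(b-a)$.

Since $G_t'(x_\pm)<0$, the first singularities of $G_t\circ\Phi_t^{-1}$ met from $\pm\infty$ are square roots at $\Phi_t(x_\pm)$. For small $t$, Lemma 3 and (2) identify these points with $c_\pm$. The stated formulas then provide the continuation. ∎

### Three observables

A cluster *separates* three faces of the map if they lie in three distinct faces of the cluster.

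**At most one cluster separates a given triple.** Suppose $\mathcal C$ does. Any other cluster $\mathcal C'$ lies in a single face of $\mathcal C$. The complement of that face is connected, avoids $\mathcal C'$, and contains at least two of the three faces. So $\mathcal C'$ does not separate them.

Let $L_\triangle$ be the size of the cluster separating three uniformly chosen distinct faces of $\mathsf M_n$, or $0$ if there is none. Dots denote $t$-derivatives. For $k\ge2$, (11) gives
$$H_k(t):=\partial_u^kF=u_0^{-k}\sum_n\omega_nt^n\,\mathbb E\sum_i(L_i)_k.$$
Marking one face in each of three distinct islands gives
$$J(t):=t^3\,\partial_uF'''(\dot q,\dot q,\dot q)=u_0^{-1}\sum_n\omega_nt^n(n)_3\,\mathbb EL_\triangle.$$

Put $e_\pm=\pm\dot c_\pm$. Equations (3), (5) and (6) yield
$$\dot H_2=\frac{e_++e_-}{2\gamma},\qquad H_3=\frac1{2\gamma^{3/2}}\Big(\frac1{A_0^+}+\frac1{A_0^-}\Big)-\frac1{u_0},\tag{12}$$
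$$J=t^3\sum_\pm\left[\Big(\frac{3A_1^\pm}{2\gamma^{1/2}}+\frac{A_0^\pm}{16\gamma^{3/2}}\Big)e_\pm^3-\frac{3e_\pm^2}{2\gamma}\,\partial_t\big(\gamma^{1/2}A_0^\pm\big)\right].\tag{13}$$
The higher $H_k$ are obtained by applying (5) repeatedly. By Lemma 4, all these identities extend from small $t$ to $(0,t_c)$.

## 5. Singularity analysis, uniformly in $p$

### Near $t_c$

Fix $p_0\in[p_c,1)$ and let $p$ range over a small neighbourhood of $p_0$. For small constants $s_0,c_0>0$, put
$$\rho=(\varepsilon^2+|s|)^{1/2},\qquad\Omega=\{s:\ |s|<s_0,\ \text{and }\operatorname{Re}s>0\text{ or }|s|<c_0\varepsilon^2\}.$$
Write $x_+=b+v_*^2$, with $v_*>0$ for $s>0$.

**Lemma 5.** *The functions $v_*,c_\pm,A_j^\pm$ extend analytically to $\Omega$. Uniformly there, $|\gamma|\asymp1$ and*
$$|v_*|\asymp\begin{cases}\rho&\text{if }\varepsilon\le0,\\|s|/\rho&\text{if }\varepsilon\ge0,\end{cases}\qquad|A_0^+|\asymp|v_*|\rho^{-1/2},\qquad|A_j^+|\le C_j\rho^{1/2-3j},$$
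$$|\partial_sc_+|\le C\rho,\qquad|\partial_sA_0^+|\le C\rho^{-3/2}.$$
*For even $d$, $c_-=-c_+$ and $A_j^-=A_j^+$. For odd $d$, the functions $c_-$, $A_j^-$ and $1/A_0^-$ are analytic in $(s,p)$ near $(0,p_0)$, and $\partial_sc_-=O(|s|)$.*

*For fixed $p>p_c$, as $s\to0$,*
$$A_0^+\sim\tfrac32\alpha\beta\kappa^{-3/2}s,\quad A_1^+\to-\alpha\kappa^{-5/2},\quad\partial_sc_+\to-\beta\kappa,\quad\gamma\to\Lambda\,\frac{b_c-a_c}4.\tag{14}$$

*Proof.* **The left endpoint.** For even $d$, use symmetry. For odd $d$, $G_{t_c}$ still has a square-root singularity at $a_c$. So $x_-$ remains a nondegenerate critical point off the cut at $t_c$. The implicit function theorem and (8) give the claims.

**The right endpoint.** Put $\varphi(s,v)=\Phi_t(b+v^2)$. By (9),
$$\partial_v\varphi=2\kappa v+3\alpha f'(g_0)\big(v^2-\beta s/2\big)+O(|v|^3+|sv|+|s|^2).\tag{15}$$

Suppose first that $p_0=p_c$. Weierstrass preparation at $(s,v,p)=(0,0,p_c)$ gives
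$$\partial_v\varphi=U\cdot(v^2+2Bv-sE).$$
Here $U(s,v,p)$, $B(s,p)$ and $E(s,p)$ are analytic, and real for real arguments. At the base point, $U>0$ and $E=\beta/2$. Also $B_0:=B(0,p)\sim c\,\varepsilon$.

On $\Omega$ we have $B^2+sE=B_0^2+\beta s/2+o(\rho^2)$ as $\rho\to0$. Hence $D=\sqrt{B^2+sE}$ is analytic there, and $\operatorname{Re}D\asymp|D|\asymp\rho$. The root that is positive for $s>0$ is
$$v_*=D-B=\frac{sE}{D+B}.\tag{16}$$
This gives the estimates for $v_*$, and also $|\partial_sD|+|\partial_sv_*|\le C/\rho$.

At $v_*$ we have $\partial_v^2\varphi=2UD$ and $f'(g)\,\partial_vg=-2v_*$. Therefore
$$A_0^+=\frac{2v_*}{f'(g)\sqrt{UD}},$$
which gives both estimates for $A_0^+$. Also, by (9),
$$\partial_sc_+=(\partial_s\varphi)(s,v_*)=-\beta\kappa+O(|s|+|v_*|)=O(\rho).$$

Next,
$$Z:=\varphi(s,v)-c_+=UD\,(v-v_*)^2\big(1+O(|v-v_*|/\rho)\big).$$
So $v$ is an analytic function of $\sqrt Z$ for $|\sqrt Z|\le c\rho^{3/2}$. On this disc $|v|\le C\rho$, and hence $|g(s,v)-g(s,v_*)|\le C\rho^2$. Cauchy's estimate gives $|A_j^+|\le C_j\rho^{2-3(j+1/2)}$.

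If $p_0>p_c$, then $\rho\asymp1$. The implicit function theorem applied to (15) gives
$$v_*=\frac{3\alpha\beta f'(g_0)}{4\kappa}\,s+O(s^2),$$
and all the bounds follow. In both cases, $|\gamma|\asymp1$ follows from Lemma 4 and continuity.

**Proof of (14).** The last display gives the limits for $A_0^+$, $\partial_sc_+$ and $\gamma$. At $s=0$ we have $Z=\kappa v^2+\alpha f'(g_0)v^3+O(v^4)$. Substituting in (9), the coefficient of $Z^{3/2}$ in $g$ is
$$\alpha\kappa^{-5/2}\big(g_2f'(g_0)+\kappa\big)=\alpha\kappa^{-5/2}.\qquad∎$$

**Lemma 6.** *On any part of $\Omega$ where $|v_*|\asymp\rho$, for $k\ge3$ and $i\ge0$,*
$$|H_k|\le C_k\rho^{10-7k/2},\qquad\big|\partial_u^i(\gamma^{1/2}/A_0^+)\big|\le C_i\rho^{-1/2-7i/2}.$$

*Proof.* Assign degree $0$ to $\gamma^{\pm1/2}$, degree $1/2$ to $1/A_0^\pm$, and degree $3j-1/2$ to $A_j^\pm$ for $j\ge1$. By Lemma 5, a monomial of degree $r$ is $O(\rho^{-r})$. By (5) and $4\gamma=c_+-c_-$, the operator $\partial_u$ preserves polynomials in these variables and raises the degree by at most $7/2$. Both $H_3+1/u$ and $\gamma^{1/2}/A_0^+$ have degree $1/2$. ∎

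### Away from $t_c$

**Lemma 7.** *For every $\delta_0>0$ there is $\eta>0$ such that $H_k$ ($k\ge2$) and $J$ extend to bounded analytic functions on*
$$\{|t|<t_c+\eta,\ |\arg t^\nu|>\delta_0\}.$$
*This holds uniformly for $p$ in compact subsets of $(0,1)$.*

*Proof.* We exhibit many pieces of the map that can be resampled without affecting the clusters. Take two parallel edges with distinct endpoints $x,y$, and fill the digon between them as follows.

- For even $d$, hang a path of $(d-2)/2$ edges from $x$.
- For odd $d$, draw a loop at $x$. Hang from $x$ a path of $(d-1)/2$ edges inside the loop, and a path of $(d-3)/2$ edges outside it, on a fixed side.

This creates $\nu$ faces of degree $d$.

Up to constant factors, $t\dot H_k$ and $J$ are sums over percolated maps with one and three marked faces respectively, the first marked face being rooted. In such a map, a *bubble* is a copy of the filled digon that contains no marked face and satisfies the following condition. For sites, its interior vertices are closed. For bonds, its interior edges are closed and its two boundary edges have the same state.

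Interior edges of bubbles are loops or bridges, while their boundary edges are neither. Each face of a bubble determines the bubble, so distinct bubbles share no face. Collapse every bubble to an edge, simultaneously. This changes neither $\sum_i(L_i)_k$ nor the size of the separating cluster.

Fix a resulting configuration $\mathfrak m$ with $m$ faces. Its preimages are obtained by replacing each non-loop edge with a string of bubbles, possibly empty. The only constraint is that each bubble of $\mathfrak m$ itself receives a nonempty string on some interior edge. The generating function of the preimages is therefore
$$\Psi(t)=\text{const}\cdot t^m\prod_e\frac1{1-c_et^\nu}\prod_{\text{bubbles of }\mathfrak m}\Big(\prod_{e\text{ interior}}\frac1{1-c_et^\nu}-1\Big).$$
Only non-loop edges occur, and the first product runs over those not interior to a bubble. The weights satisfy $c\le c_e\le2$. Also $2t_c^\nu<1$, because strings of filled digons contribute $\sum_j(2t_c^\nu)^j$ to the finite sum $\sum_mN(2,m)t_c^m$.

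The map $\mathfrak m$ has at least $m/2$ non-loop edges, since it contains a spanning tree. Each bubble has at most $d$ interior edges and two boundary edges, and an edge bounds at most two bubbles. So the first product has at least $cm$ factors.

Consequently, for $||t|-t_c|\le\eta$ and $|\arg t^\nu|>\delta_0$,
$$|\Psi(t)|\le e^{-c(\delta_0)m}\,\Psi(|t|)\le e^{(C\eta-c(\delta_0))m}\,\Psi(t_c-\eta).$$
For small $\eta$, the sum over $\mathfrak m$ is dominated by the original series at $t_c-\eta$. That series is bounded uniformly in $p$. ∎

**Transfer rule.** Lemmas 5 and 7 provide a $\Delta$-domain independent of $p$. Apply Cauchy's formula on the usual contour [FS, §VI.3], along which $|s|\ge n^{-1/2}$. The contributions to $t_c^n[t^n]$ are as follows, uniformly in $p$.

- A term $s^r$ contributes $\nu n^{-1-r/2}\big(1/\Gamma(-r/2)+o(1)\big)$. For $r\in\{0,2\}$ its contribution is exponentially small.
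- An error $O(|s|^r)$ on the contour contributes $O(n^{-1-r/2})$.
- The part of the contour away from the singularities contributes an exponentially small amount.

## 6. Upper bounds, susceptibility and the giant cluster

### Inside the window

If $\lambda$ is bounded, then $\rho^2\asymp|s|$ and $|v_*|\asymp\rho$ on the contour. Lemma 6 gives $H_k=O(|s|^{5-7k/4})$ for $k\ge3$. Transferring and dividing by $\omega_n$, we get
$$\mathbb E\sum_i(L_i)_k=O(n^{7k/8}).$$
This proves the moment bounds and the upper bound in (a).

### Below the window

For $\varepsilon<0$ and $k\ge3$, Lemma 6 gives $|H_k|\le C_k|\varepsilon|^{10-7k/2}$ throughout $\Omega$.

At $s=0$ we have $v_*=2|B_0|>0$, so both critical points lie off $[a_c,b_c]$. By (8), the $s$-derivatives of all $c_\pm$ and $A_j^\pm$ vanish at $0$. Hence so does that of $H_k$. Cauchy's estimates on $|s|<c_0\varepsilon^2$ give
$$H_k=H_{k,0}+H_{k,2}s^2+O\big(|\varepsilon|^{4-7k/2}|s|^3\big).$$
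This also holds on the rest of $\Omega$, where each term is separately bounded by the error term. The two coefficients are at most polynomial in $n$. Transfer gives
$$\mathbb E\sum_i(L_i)_k\le C_k\,n|\varepsilon|^{4-7k/2}=C_k\lambda^4|\varepsilon|^{-7k/2}.$$
Markov's inequality with $k>4/\eta$ proves the upper bound in (c).

For the susceptibility, use $\Phi_t'(x_+)=0$ and (7) with $j=d$:
$$e_+=f'(G_t(x_+))\,(\partial_tG_t)(x_+)=\frac{\Theta(s,v_*,p)}{v_*}.\tag{17}$$
Here $\Theta$ is analytic near $(0,0,p_c)$ and positive at that point. For even $d$ we have $e_-=e_+$, and for odd $d$ the function $e_-$ is analytic near $(0,p_c)$. So (12) gives $\dot H_2=O(1/|\varepsilon|)$ on $\Omega$.

By (16), $\partial_sv_*|_{s=0}\sim\beta/(4|B_0|)$ as $\varepsilon\to0$. Differentiating (17) and using Cauchy's estimates as before,
$$t\dot H_2=\text{const}-(K+o(1))|\varepsilon|^{-3}s+O(|\varepsilon|^{-5}|s|^2),\qquad K>0,$$
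where the $o(1)$ depends only on $\varepsilon$. Transfer gives
$$\mathbb E\sum_i(L_i)_2=K_2\,n|\varepsilon|^{-3}\big(1+o(1)+O(\lambda^{-2})\big).$$
Since $\sum_iL_i\le V_n$, the susceptibility statement follows.

### Above the window

Passing to subsequences, assume $p\to p_0\in[p_c,1)$. Lemma 5 gives $|e_\pm|\le C\rho/|s|$. By (12) and (13), the functions $sH_3$ and $s^3J$ are analytic on $\Omega$, with
$$|sH_3|\le C\rho^{3/2},\qquad|s^3J|\le C\rho^{1/2}.$$
By (14), their values at $s=0$ are
$$K_H=\frac2{3\nu\alpha\beta}\Big(\frac\kappa\gamma\Big)^{3/2},\qquad K_J=\frac{3\alpha\beta^3}{16\nu}\Big(\frac\kappa\gamma\Big)^{1/2},\qquad\gamma=\Lambda\,\frac{b_c-a_c}4.$$
Use Cauchy's estimates for $|s|<c_0\varepsilon^2/2$, and the displayed bounds elsewhere. Since $\kappa\asymp\varepsilon$, this gives on $\Omega$
$$H_3=K_Hs^{-1}\big(1+O(|s|/\varepsilon^2)\big),\qquad J=K_Js^{-3}\big(1+O(|s|/\varepsilon^2)\big).$$
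After transfer, these relative errors become $O(\lambda^{-2})$.

At $p=1$ we have $W=G_t$. By (9), the same leading terms then hold with $\kappa=\Lambda=1$. In that case $L_1=L_\triangle=V_n$. Comparing general $p$ with $p=1$ gives
$$\mathbb E\sum_i(L_i)_3\sim(\theta V_n)^3,\qquad\mathbb EL_\triangle\sim\theta V_n.$$

Put $y_i=(L_i-2)_+/(\theta V_n)$. Since $L_1\ge L_\triangle$ and $\theta V_n\to\infty$, we have $\mathbb Ey_1\ge1-o(1)$ and $\mathbb E(y_1^3+y_2^3)\le1+o(1)$. Therefore
$$\mathbb E\big[(y_1-1)^2(y_1+2)+y_2^3\big]=\mathbb E(y_1^3+y_2^3)-3\,\mathbb Ey_1+2\longrightarrow0.$$
So $y_1\to1$ and $y_2\to0$ in probability. Finally, $\kappa$ has a simple zero at $p_c$, and $\Lambda$ is continuous and positive there. Hence $\theta\sim K_1\varepsilon^{1/2}$, and (b) is proved.

## 7. The lower bound

A *Boltzmann disc* of perimeter $\ell$ is a disc chosen with probability proportional to $t_c^m$, where $m$ is its number of inner faces. When $d$ is even, $\ell$ is even. We percolate the whole disc, boundary included.

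**Proposition 8.** *There is $c>0$ such that, if $\ell$ is large enough and $\varepsilon^2\ell$ is small enough, a Boltzmann disc of perimeter $\ell$ contains a cluster with at least $c\ell^{7/4}$ vertices with probability at least $c$.*

*Proof.* Take $s=1/\ell$. Then $v_*\asymp\rho\asymp\ell^{-1/2}$, $A_0^+\asymp\ell^{-1/4}$ and $b^\ell\asymp b_c^\ell$.

Allow the underlying map to have faces of degree $\ell$ as well, with a small weight $t'$. For small $t$, the gasket decomposition and Lemmas 3 and 4 are unchanged. Let $\delta$ be the derivative of the cluster weights in $t'$ at $t'=0$. Then
$$T(u):=F'''(\dot q,\dot q,\delta)=\frac1\ell\sum_{\mathfrak d}t^{m(\mathfrak d)-2}\sum_{f_1\ne f_2}\mathbb E\big[(u/u_0)^{|\mathcal C|};\ \mathcal C\text{ exists}\big].\tag{18}$$
Here $\mathfrak d$ runs over discs of perimeter $\ell$, and $f_1,f_2$ run over its $m(\mathfrak d)$ inner faces. The cluster $\mathcal C$ is the unique one separating $f_1$, $f_2$ and the root face. Let $T^+$ be the "$+$" term of $T$ in (6).

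**Step 1: the total weight.** We have $\delta c_+=f'(G_t(x_+))\,(\partial_{q_\ell}G_t)(x_+)$. In (7) with $j=\ell$, we have $1-\zeta=O(\ell^{-1/2})$. The central limit theorem then gives $\sum_rr\zeta^r\pi_\ell(r)\ge c\sqrt\ell$. Hence $\delta c_+\ge cb_c^\ell$. By (17), $\dot c_+\asymp\ell^{1/2}$. Therefore
$$T^+(u_0)=\tfrac12(A_0^+)^2\,\dot c_+^2\,\delta c_+\ge c\,\ell^{1/2}b_c^\ell.\tag{19}$$

**Step 2: $-A_1^+\asymp\ell^{5/4}$.** Put $v=v_*(1+w)$. As $\ell\to\infty$ and $\varepsilon^2\ell\to0$, we have $B=o(v_*)$. So, locally uniformly in complex $w$,
$$\varphi(s,v)-c_+=U_0v_*^3\big(w^2+w^3/3+o(1)\big),$$
$$g(s,v)-g(s,v_*)=-g_2v_*^2\big(2w+w^2+o(1)\big),$$
where $U_0=U(0,0,p_c)$. If $\tau=w\sqrt{1+w/3}$, then
$$2w+w^2=2\tau+\tfrac23\tau^2-\tfrac7{36}\tau^3+O(\tau^4).$$
Thus $-A_1^+\sim\frac7{36}g_2U_0^{-3/2}v_*^{-5/2}$, as claimed.

**Step 3: much of the weight comes from large powers of $u$.** By (1), $S$ and $\gamma$ are power series in $(t,\sqrt u)$ with nonnegative coefficients. For $\gamma$, write the last equation of (1) as
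$$\gamma=\sqrt u\,\big(1-\langle Q(X)\cos\psi\rangle/\gamma\big)^{-1/2}.$$
The series $h_+(\dot q)$, $h_+(\delta)$ and $\xi:=1-\mu_+$ therefore have nonnegative coefficients too. By (6), $T^+$ is $1/\mu_+=1/(1-\xi)$ times a series with nonnegative coefficients.

At $u_0$, the functions $T^+$ and $\partial_u^i(1/\mu_+)$ continue analytically along $(0,t_c)$, by Lemma 4, (5) and (7). By Pringsheim's theorem, their series converge there.

Choose a term of $1/\mu_+$ with probability proportional to its value at $(t,u_0)$, and let $Y$ be its exponent of $u$. Up to a constant factor, $1/\mu_+=\gamma^{1/2}/A_0^+$. So (5) and Step 2 give
$$\mathbb EY=u_0\,\partial_u\log\frac{\gamma^{1/2}}{A_0^+}=-\frac{3u_0A_1^+}{2\gamma^{1/2}(A_0^+)^2}+O(1/A_0^+)\asymp\ell^{7/4}.$$
Lemma 6 gives $\mathbb EY^2=O(\ell^{7/2})$. By the Paley–Zygmund inequality, $\mathbb P(Y\ge c\ell^{7/4})\ge c$.

The corresponding random exponent for $T^+$ is $Y$ plus an independent nonnegative variable. Hence the terms of $T^+$ with exponent at least $c\ell^{7/4}$ have total weight at least $cT^+(u_0)$.

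**Step 4: from $T^+$ to $T$.** Changing the sign of $\sqrt u$ exchanges the two terms of (6). So $T$ is twice the part of $T^+$ that is even in $\sqrt u$.

For even $d$, the series $T^+$ is already even. For odd $d$, the island with a single face gives $q_d\ge p^{d/2}t$ coefficientwise. Hence, coefficientwise,
$$T^+\ge\xi T^+\ge c\,t\,u^{(d-2)/2}\,T^+.$$
Each odd term is thus bounded by a constant times an even term of higher exponent, and distinct odd terms use distinct even terms.

In both cases, (19) shows that the terms of $T$ with exponent at least $c\ell^{7/4}$ have weight at least $c\ell^{1/2}b_c^\ell$.

**Step 5: conclusion.** Since $t=t_c(1-\ell^{-2})$, we have $m^2t^{m-2}\le C\ell^4t_c^m$ for all $m$. So (18) gives
$$c\,\ell^{1/2}b_c^\ell\le C\ell^3\sum_{\mathfrak d}t_c^{m(\mathfrak d)}\,\mathbb P\big(L_1(\mathfrak d)\ge c\ell^{7/4}\big).$$
Dividing by the partition function and using (10) proves the proposition. ∎

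### Finding many discs in $\mathsf M_n$

Open the root edge of $\mathsf M_n$ to obtain a disc of perimeter $2$. Then repeatedly delete the root edge, re-rooting by a fixed rule. A deletion either merges an inner face with the root face, or splits the disc in two. In the second case, discard the component with fewer faces. The discarded discs are vertex-disjoint subgraphs of $\mathsf M_n$.

On the local limit of $\mathsf M_n$ [St], where the finite component is discarded, this is the lazy peeling process. We use the following results of Budd [Bu]. They hold for all regular critical weight sequences, and in particular for critical $d$-angulations.

- Given the perimeter process $(P_i)$, the discarded discs are independent Boltzmann discs. A jump of $-\ell-2$ corresponds to a disc of perimeter $\ell$.
- The process $(k^{-2/3}P_{\lfloor k\tau\rfloor})_{\tau\ge0}$ converges in the Skorokhod topology to a multiple of the spectrally negative $3/2$-stable process conditioned to stay positive.
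- The number of vertices discarded in $k$ steps, divided by $k^{4/3}$, converges in law.

Consider a history of $k$ steps, including its discarded discs, which removes $r<n/2$ faces and ends with perimeter $\ell$. Its probability in $\mathsf M_n$ is $N(\ell,n-r)/N(2,n)$. Its probability in the infinite map is the limit of this ratio as $n\to\infty$. By Lemma 2, the two are asymptotically equivalent, uniformly for $\ell=o(\sqrt n)$ and $r=o(n)$.

By Euler's formula, $r$ is at most $k$ plus twice the number of discarded vertices. So if $k=o(n^{3/4})$, the laws of the first $k$ steps in the two maps are at total variation distance $o(1)$.

Now assume $\varepsilon\to0$ and put $n_*=\min(n,\varepsilon^{-4})$. Let $j\to\infty$ be any sequence with $j=o(\sqrt{n_*})$. Choose $k$ with
$$j\ll k^{2/3}\ll\sqrt{n_*}.$$

The limiting stable process has infinitely many jumps in $(0,1)$. Hence the number of discs of perimeter at least $j$ discarded in the first $k$ steps tends to infinity in probability. With high probability, all these discs have perimeter $o(\sqrt{n_*})$, so Proposition 8 applies to each of them.

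Given their perimeters, the discs are independent. Being disjoint, they also carry independent percolations. A cluster of any of them is contained in a cluster of the whole map. Therefore
$$\mathbb P\big(L_1\ge cj^{7/4}\big)\to1.$$
Since $j=o(\sqrt{n_*})$ was arbitrary,
$$\lim_{A\to\infty}\liminf_{n\to\infty}\mathbb P\big(L_1\ge A^{-1}n_*^{7/8}\big)=1.$$

In case (a) we have $n_*\asymp n$, and in case (c) we have $n_*^{7/8}=|\varepsilon|^{-7/2}$. This proves both lower bounds and completes the proof of the theorem. ∎

## References

- [AC] O. Angel, N. Curien, Percolations on random maps I: half-plane models, *Ann. Inst. H. Poincaré Probab. Stat.* 51 (2015).
- [AM] M. Albenque, L. Ménard, Geometric properties of spin clusters in random triangulations coupled with an Ising model, arXiv:2201.11922.
- [An] O. Angel, Growth and percolation on the uniform infinite planar triangulation, *Geom. Funct. Anal.* 13 (2003).
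- [BBG] G. Borot, J. Bouttier, E. Guitter, A recursive approach to the O(n) model on random maps via nested loops, *J. Phys. A* 45 (2012).
- [BCM] O. Bernardi, N. Curien, G. Miermont, A Boltzmann approach to percolation on random triangulations, *Canad. J. Math.* 71 (2019); arXiv:1705.04064.
- [BDG] J. Bouttier, P. Di Francesco, E. Guitter, Planar maps as labeled mobiles, *Electron. J. Combin.* 11 (2004).
- [BG] G. Borot, E. Garcia-Failde, Simple maps, Hurwitz numbers, and topological recursion, *Comm. Math. Phys.* 380 (2020).
- [Bi] P. Biane, On the free convolution with a semi-circular distribution, *Indiana Univ. Math. J.* 46 (1997).
- [Bu] T. Budd, The peeling process of infinite Boltzmann planar maps, *Electron. J. Combin.* 23 (2016); arXiv:1506.01590.
- [CK] N. Curien, I. Kortchemski, Percolation on random triangulations and stable looptrees, *Probab. Theory Related Fields* 163 (2015).
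- [CR] N. Curien, L. Richier, Duality of random planar maps via percolation, *Ann. Inst. Fourier* 70 (2020).
- [Dr] M. Drmota, Systems of functional equations, *Random Structures Algorithms* 10 (1997).
- [Ey] B. Eynard, *Counting Surfaces*, Birkhäuser, 2016.
- [FS] P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.
- [Me] L. Ménard, Percolation probability and critical exponents for site percolation on the UIPT, arXiv:2201.11920.
- [MN] L. Ménard, P. Nolin, Percolation on uniform infinite planar maps, *Electron. J. Probab.* 19 (2014).
- [NS] A. Nica, R. Speicher, *Lectures on the Combinatorics of Free Probability*, Cambridge University Press, 2006.
- [Ri] L. Richier, Universal aspects of critical percolation on random half-planar maps, *Electron. J. Probab.* 20 (2015).
- [St] R. Stephenson, Local convergence of large critical multi-type Galton–Watson trees and applications to random maps, *J. Theoret. Probab.* 31 (2018).
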